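\documentclass[10pt,a4paper]{scrartcl}

\usepackage[left=3cm,right=4cm,top=3cm,bottom=5cm,includeheadfoot]{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\ssq}{\subseteq}
\newcommand{\oac}{\overline{\mathrm{ac}}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\dist}{\operatorname{dist}}
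\newcommand{\uboxdim}{\overline{\dim}_{\mathrm B}}
\newcommand{\oplam}{\mbox{\Large $\curlywedge$}}
\newenvironment{claimproof}
  {\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{\Large$\circ$}}
  {\end{proof}}

\title{Amorphic complexity and the classification problem for quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that amorphic complexity measures how hard it is to classify quasicrystals.
For $d\geq 3$, consider the conjugacy relation on the regular model sets in $\R^d$ whose amorphic complexity is at most $s$.
We prove that these relations form a strictly increasing chain under Borel reducibility as $s$ runs through $[d,\infty]$.
Such a chain already occurs within a single Euclidean cut and project scheme, where it is parametrised by the box dimension of the boundary of the window.
We further show that the classification problem becomes strictly harder with each space dimension, for regular model sets, for repetitive Delone sets and for minimal subshifts.
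The proofs rest on a sharp bound, in terms of amorphic complexity, for the information contained in a typical patch.
\end{abstract}

\section{Introduction}\label{sec: intro}

The classification of systems up to conjugacy is one of the oldest themes of topological dynamics.
In the theory of aperiodic order, it takes a concrete form.
A quasicrystal is modelled by a Delone set, the translates of this set generate a dynamical system, and one would like to know when two such systems are conjugate.
The central examples are the regular model sets produced by Meyer's cut and project method \cite{Meyer,BaakeGrimm}.
Here, the classical invariants say little: entropy vanishes, and all regular model sets from one Euclidean scheme have the same dynamical spectrum.
This led Fuhrmann, Gr\"oger, J\"ager and Kwietniak \cite{FGJK} to extend amorphic complexity \cite{FGJ} to group actions and to relate it to the fractal geometry of the window.
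The invariant has since been computed for many inflation tilings \cite{BGG}.
For polyhedral windows, the conjugacy classes were described by Kellendonk and Sadun \cite{KS17}.
These works leave open how difficult the classification problem itself is, and what its difficulty depends on.

The established way to compare classification problems is Borel reducibility.
Clemens \cite{Clemens} proved that conjugacy of subshifts is a universal countable Borel equivalence relation, and that its complexity is the same in all dimensions.
His examples are not minimal.
Gao, Jackson and Seward \cite{GJS} showed that minimal subshifts cannot be classified by real numbers, and asked how the complexity of their conjugacy relation depends on the acting group \cite[Problem~9.4.11]{GJS}.
Partial answers for Toeplitz subshifts are due to Sabok and Tsankov \cite{SabokTsankov} and to Kaya \cite{Kaya}; see \cite{Deka,Dai} for general Cantor minimal systems.

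In this article, we prove that the difficulty of classifying quasicrystals grows strictly with amorphic complexity and with the dimension.
The second statement is an analogue of the theorem of Thomas \cite{Thomas}, which builds on work of Hjorth, that the classification of torsion-free abelian groups becomes strictly harder with each rank.
The first one exhibits a continuum of different complexities within one natural problem.
That Borel reducibility admits such chains among countable Borel equivalence relations is a theorem of Adams and Kechris \cite{AdamsKechris}.

Let us fix some terminology.
We denote by $\mc C_d$ the compact metrisable space of closed subsets of $\R^d$ with the Chabauty--Fell topology, and by $\dist$ a compatible metric.
The \emph{hull} $\Omega(\Lambda)$ of $\Lambda\in\mc C_d$ is the closure of $\{\Lambda-t\;|\;t\in\R^d\}$.
We write $\Lambda\cong\Lambda'$ if the translation actions on the two hulls are topologically conjugate.
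A \emph{Delone set} is a uniformly discrete and relatively dense subset of $\R^d$.
It has \emph{finite local complexity} if $\Lambda-\Lambda$ is locally finite.
In that case, the hull is the same as in the usual local matching topology \cite{BaakeLenz}.
We call a Delone set \emph{repetitive} if it has finite local complexity and its hull is minimal.

Two elements $\Lambda_1,\Lambda_2$ of a hull $\Omega$ are \emph{$(\delta,\nu)$-separated} if the set of $t\in\R^d$ with $\dist(\Lambda_1-t,\Lambda_2-t)\geq\delta$ has upper density at least $\nu$ along the cubes $[-n,n]^d$.
With $\Sep(\Omega,\delta,\nu)$ the supremum of the cardinalities of sets of pairwise $(\delta,\nu)$-separated elements, the \emph{(upper) amorphic complexity} is
\[
 \oac(\Omega)=\sup_{\delta>0}\varlimsup_{\nu\to0}\frac{\log\Sep(\Omega,\delta,\nu)}{-\log\nu}.
\]
It is a conjugacy invariant and does not depend on the metric \cite{FGJK}.

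A \emph{Euclidean cut and project scheme} $(\R^d,H,\mc L)$ consists of a Euclidean space $H$ and a lattice $\mc L\ssq\R^d\times H$ which projects injectively to $\R^d$ and densely to $H$.
For $x$ in the first projection of $\mc L$, we define $x^*$ by $(x,x^*)\in\mc L$.
A \emph{regular window} is a non-empty compact set $W\ssq H$ which is the closure of its interior and has a boundary of measure zero.
It defines the \emph{regular model set} $\oplam(W)=\{x\;|\;x^*\in W\}$.
By \cite[Theorem~1.3]{FGJK}, the amorphic complexity of this set is controlled by the upper box dimension of $\partial W$:
\begin{equation}\label{eq: FGJK}
 \oac\big(\Omega(\oplam(W))\big)\leq\frac{\dim H}{\dim H-\uboxdim(\partial W)}.
\end{equation}

For $s\in[1,\infty]$, let $\mc D(d,s)$ be the class of repetitive Delone sets in $\R^d$ whose hull has amorphic complexity at most $s$.
Let $\mc M(d,s)$ be the subclass of regular model sets from Euclidean schemes.
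These classes carry the Borel structure inherited from $\mc C_d$.
A class $\mc K$ is \emph{Borel reducible} to a class $\mc K'$, written $\mc K\leq_B\mc K'$, if there is a Borel map $g\colon\mc K\to\mc K'$ such that $\Lambda\cong\Lambda'$ if and only if $g(\Lambda)\cong g(\Lambda')$.
In this case, complete invariants for $\mc K'$ yield complete invariants for $\mc K$.
We write $\mc K<_B\mc K'$ if there is a reduction in this direction but none in the other.

\begin{theorem}\label{thm: ac}
 Let $d\geq3$ and $1\leq r<s\leq\infty$ with $s\geq d$.
 Then $\mc M(d,s)$ is not Borel reducible to $\mc D(d,r)$.
 In particular,
 \[
  \mc M(d,r)<_B\mc M(d,s)\qquad\text{and}\qquad\mc D(d,r)<_B\mc D(d,s).
 \]
\end{theorem}

We next vary the dimension.
Let $\mc S(d)$ be the class of minimal $\Z^d$-subshifts over finite alphabets, with its usual Borel structure and the relation of topological conjugacy.

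\begin{theorem}\label{thm: dimension}
 For every $d\geq1$, the class $\mc M(d+1,d+1)$ is not Borel reducible to $\mc D(d,\infty)$.
 Moreover,
 \[
  \mc M(d,\infty)<_B\mc M(d+1,\infty),\quad
  \mc D(d,\infty)<_B\mc D(d+1,\infty),\quad
  \mc S(d)<_B\mc S(d+1).
 \]
\end{theorem}

Thus, classifying the regular model sets in $\R^3$ cannot be reduced to classifying all repetitive Delone sets in the plane, even if we allow the latter to have positive entropy.
The last inequality contrasts with Clemens' result for non-minimal subshifts.

Behind both theorems is the exponent $d(1-1/s)$.
Note that for $H=\R^d$, this is the dimension of $\partial W$ at which the right-hand side of \eqref{eq: FGJK} equals $s$.
In Section~\ref{sec: model sets}, we specify for each $D\geq2$ one scheme $(\R^D,\R^D,\mc L_D)$.
Let $\mc W(D,m)$ be the class of its repetitive regular model sets with $\uboxdim(\partial W)\leq m$.

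\begin{theorem}\label{thm: windows}
 Suppose that $D\geq3$ and $m\in[D-1,D)$, or that $D=2$ and $m=1$.
 If $d(1-1/r)<m$ or $d\leq m$, then $\mc W(D,m)$ is not Borel reducible to $\mc D(d,r)$.
 In particular, $\mc W(D,m')<_B\mc W(D,m)$ whenever $D\geq 3$ and $D-1\leq m'<m<D$.
\end{theorem}

The proof has three parts.
In Section~\ref{sec: information}, we show that a typical patch of radius $L$ of a member of $\mc D(d,r)$ can be described by $L^{d(1-1/r)+o(1)}$ bits, in a code which is common to the whole class.
In Section~\ref{sec: obstruction}, we define a group action with infinitely many layers, each of which brings about $L^m$ independent bits to the origin within $L$ steps.
No class with descriptions of length $O(L^m)$ can accommodate this action.
In Section~\ref{sec: model sets}, we realise the action by conjugacies between members of $\mc W(D,m)$.
The idea of turning a counting invariant into an obstruction to realisation is familiar from the slow entropy of Katok and Thouvenot \cite{KatokThouvenot}.
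A difficulty in our setting is that conjugacies between Delone sets need not be given by local rules \cite{Petersen,RadinSadun}.
Section~\ref{sec: close} provides the substitute.

Our results do not cover the range $r<s<d$.
In the plane, they give only one jump, at amorphic complexity two.
This leaves the following question.
\begin{center}
 \textit{Is $\mc M(2,r)<_B\mc M(2,s)$ whenever $2\leq r<s$?}
\end{center}

\section{Basic properties of close Delone sets}\label{sec: close}

This section contains two consequences of finite local complexity, together with a way of passing from subshifts to Delone sets.
Throughout, $\N$ contains $0$, the space $\R^d$ carries the maximum norm, and $B_L=(-L,L)^d$.

We say that $\Lambda,\Lambda'\in\mc C_d$ are \emph{$(L,\eps)$-close} if each point of either set which lies in $B_L$ is at distance at most $\eps$ from a point of the other set.
This is a closed relation, and these relations form a base of the uniform structure of $\mc C_d$.
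A subset of $\mc C_d$ is \emph{$(L,\eps)$-small} if its elements are pairwise $(L,\eps)$-close.

Given $\rho\geq1\geq\kappa>0$, we say that $\Lambda$ is of \emph{type $(\rho,\kappa)$} if it meets every closed ball of radius $\rho$ and distinct elements of $(\Lambda-\Lambda)\cap B_{5\rho}$ are at distance at least $\kappa$.
In particular, distinct points of $\Lambda$ are then at distance at least $\kappa$.
The sets of a given type form a closed invariant subset of $\mc C_d$.
Every Delone set of finite local complexity is of some type.

If $\Lambda$ is of type $(\rho,\kappa)$ and $L>\rho$, then any two points of $\Lambda\cap B_L$ are joined by a chain in $\Lambda\cap B_L$ with steps of length at most $3\rho$.
Indeed, both points are within $\rho$ of $B_{L-\rho}$, and we can shadow a segment in $B_{L-\rho}$ by points of $\Lambda$.

The first lemma says that accuracy can be restored at a cost which does not depend on the size of the patch.

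\begin{lemma}\label{lem: refine}
 Fix a type $(\rho,\kappa)$ and put $\eps=\kappa/5$.
 For every $\delta>0$ there is $K\in\N$ such that for all $L>\rho$, each $(L,\eps)$-small family of sets of type $(\rho,\kappa)$ is a union of at most $K$ families which are $(L-1,\delta)$-small.
\end{lemma}
\begin{proof}
 Fix a member $\Lambda_0$ of the family and put $P=\Lambda_0\cap B_L$.
 For each member $\Lambda$ and each $p\in P$, there is a unique point $p+u_\Lambda(p)\in\Lambda$ with $|u_\Lambda(p)|\leq\eps$.
 Suppose $p,q,p',q'\in P$ satisfy $p-q=p'-q'$ and $|p-q|\leq3\rho$.
 The two corresponding differences of points of $\Lambda$ lie in $B_{5\rho}$ and differ by at most $4\eps<\kappa$, so they coincide.
 Hence, $u_\Lambda$ belongs to the vector space $\mc V$ of all maps $u\colon P\to\R^d$ for which $u(p)-u(q)$ depends only on $p-q$ whenever $|p-q|\leq3\rho$.

 By the observation on chains, an element of $\mc V$ is determined by one of its values and by these increments.
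 The number of increments is bounded in terms of $d$, $\rho$ and $\kappa$, and so is $\dim\mc V$.
 We equip $\mc V$ with the supremum norm.
 By a volume comparison, its closed ball of radius $\eps$ is covered by $K$ sets of diameter at most $\delta$, where $K$ depends only on $\eps/\delta$ and the bound for the dimension.
 Finally, each point of $\Lambda\cap B_{L-1}$ has the form $p+u_\Lambda(p)$ with $p\in P$.
 Therefore, $\|u_\Lambda-u_{\Lambda'}\|\leq\delta$ implies that $\Lambda$ and $\Lambda'$ are $(L-1,\delta)$-close.
\end{proof}

The second lemma is a form of the Gottschalk--Hedlund argument; compare the shape conjugacies of \cite{KS14,KS17}.

\begin{lemma}\label{lem: rigid}
 Let $\Lambda$ and $\Lambda'$ be repetitive and of type $(\rho,\kappa)$.
 If their Hausdorff distance is at most $\eps=\kappa/5$, then $\Lambda\cong\Lambda'$.
\end{lemma}
\begin{proof}
 Let $J$ be a minimal subset of the orbit closure of $(\Lambda,\Lambda')$ in $\Omega(\Lambda)\times\Omega(\Lambda')$.
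 It projects onto both hulls, and each pair in $J$ has Hausdorff distance at most $\eps$.
 By symmetry, it suffices to show that $(\Lambda_1,\Lambda_2),(\Lambda_1,\Lambda_3)\in J$ implies $\Lambda_2=\Lambda_3$.

 For $p\in\Lambda_1$, let $p_2\in\Lambda_2$ and $p_3\in\Lambda_3$ be the points within $\eps$ of $p$.
 If $p,q\in\Lambda_1$ and $|p-q|\leq3\rho$, then $p_2-q_2$ and $p_3-q_3$ belong to $(\Lambda'-\Lambda')\cap B_{5\rho}$ and differ by at most $4\eps$.
 So they are equal.
 It follows that $\Lambda_3=\Lambda_2+t$ for some $t$ with $|t|\leq2\eps$.

 Translating the second coordinate by $t$ maps $J$ to a minimal set which meets $J$, and hence to $J$.
 Thus, $(\Lambda_1,\Lambda_2+nt)\in J$ for all $n\in\N$.
 If $p_2+nt$ is within $\eps$ of $p$, then $p_2+(n+1)t$ is within $3\eps$ of $p$.
 As $4\eps<\kappa$, it must be the point of $\Lambda_2+(n+1)t$ which is within $\eps$ of $p$.
 By induction, the sequence $(p_2+nt)$ is bounded, so that $t=0$.
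\end{proof}

Now let $X\ssq\mc A^{\Z^d}$ be a minimal subshift with shift action $\sigma$.
Its \emph{suspension} is the $\R^d$-action on the quotient of $X\times\R^d$ by the identifications $(\xi,t+u)\sim(\sigma^u\xi,t)$, $u\in\Z^d$.
Choose distinct numbers $\tau_a\in(0,1/4)$ for $a\in\mc A$.
Let $\theta\colon X\to[0,1]^d$ be a continuous map whose $i$-th coordinate is invariant under $\sigma^{e_l}$ for all $l\neq i$.
We set
\begin{equation}\label{eq: Psi}
 \Psi(\xi)=\bigcup_{u\in\Z^d}\big\{x_u,\;x_u+\tau_{\xi(u)}e_1\big\},
 \qquad\text{where }x_u=u+\tfrac1{10}\theta(\sigma^u\xi).
\end{equation}

\begin{lemma}\label{lem: suspension}
 For each $\xi\in X$, the hull of $\Psi(\xi)$ is conjugate to the suspension of $X$.
 Two minimal subshifts are conjugate if and only if their suspensions are.
\end{lemma}
\begin{proof}
 Since $\Psi(\sigma^u\xi)=\Psi(\xi)-u$, the map $(\xi,t)\mapsto\Psi(\xi)-t$ is a factor map from the suspension onto the hull.
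 The points $x_u$ are precisely the points of $\Psi(\xi)$ which are followed by another point at distance less than $1/4$ in direction $e_1$.
 This distance gives the symbol $\xi(u)$.
 Further, $x_{u+e_i}$ is the next such point after $x_u$ in direction $e_i$.
 Hence, $\Psi(\xi)-t$ determines the class of $(\xi,t)$, which proves the first statement.

 A conjugacy of subshifts clearly induces one of their suspensions.
 Conversely, each suspension factors onto $\T^d=\R^d/\Z^d$ by $(\xi,t)\mapsto t$.
 By minimality, two factor maps onto $\T^d$ differ by a constant.
 After composition with a translation, a conjugacy of suspensions therefore preserves the fibres over $0$, which are the subshifts.
\end{proof}

Take $\theta=0$, regard all alphabets as subsets of $\N$, put $\tau_a=2^{-a-3}$, and select $\xi\in X$ in a Borel way.
The lemma then gives
\begin{equation}\label{eq: subshifts to Delone}
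 \mc S(d)\leq_B\mc D(d,\infty).
\end{equation}

\section{On the information in a typical patch}\label{sec: information}

For our purposes, it is not enough to count the patches of a single Delone set.
We need a short list of patches which serves all members of a class at once.

\begin{definition}\label{def: compressible}
 A class $\mc K$ of repetitive Delone sets in $\R^d$ is \emph{$m$-compressible} if for every $\eps>0$ there are $C>0$ and collections $\mc N_L$, $L\geq1$ an integer, with the following properties.
 \begin{enumerate}
  \item[(i)] $\mc N_L$ consists of at most $\exp(CL^m)$ subsets of $\mc C_d$, each of which is $(L,\eps)$-small.
  \item[(ii)] For each $\Lambda\in\mc K$, the hull $\Omega(\Lambda)$ meets a member of $\mc N_L$ for all sufficiently large $L$.
 \end{enumerate}
\end{definition}

The aim of this section is the following bound.

\begin{theorem}\label{thm: compress}
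 The class $\mc D(d,r)$ is $m$-compressible if $d(1-1/r)<m$ or $d\leq m$.
\end{theorem}

Finite amorphic complexity provides many almost periods, but listing them would take too many bits.
We replace them by a large sumset with small summands.

\begin{lemma}\label{lem: sumset}
 Let $P\ssq\Z^d$ be a finite set containing $0$ and let $k,K\geq1$ be integers.
 There are $U_1,\dots,U_k\ssq P$, each with at most $K$ elements, such that
 \[
  \#(U_1+\dots+U_k)\geq\min\big\{(K/2)^k,\;\#P/(2K)\big\}.
 \]
\end{lemma}
\begin{proof}
 Let $\Sigma$ be the sum of the sets chosen so far, starting from $\Sigma=\{0\}$.
 If $\#\Sigma>\#P/(2K)$, we choose $\{0\}$ as the next set.
 Otherwise, every set $T$ with $\#T\leq K\cdot\#\Sigma$ satisfies
 \[
  \sum_{u\in P}\#\big((\Sigma+u)\cap T\big)\leq\#\Sigma\cdot\#T\leq\#\Sigma\cdot\#P/2.
 \]
 So some translate $\Sigma+u$ with $u\in P$ has at least half of its points outside $T$.
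 Choosing $K$ such translates in turn, we obtain $U\ssq P$ with $\#(\Sigma+U)\geq(K/2)\cdot\#\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: compress}]
 Put $Q_L=[-L,L]^d\cap\Z^d$.
 Given $\eps>0$, choose $\eps_0>0$ such that sets at distance at most $\eps_0$ in $\mc C_d$ are $(1,\eps)$-close.
 Then $\Lambda$ and $\Lambda'$ are $(L,\eps)$-close provided that
 \begin{equation}\label{eq: close on Q}
  \dist(\Lambda-x,\Lambda'-x)\leq\eps_0\quad\text{for all }x\in Q_L.
 \end{equation}
 If $d\leq m$, it suffices to partition $\mc C_d$ into finitely many cells of diameter at most $\eps_0$ and to group the sets $\Lambda$ according to the cells of $\Lambda-x$, $x\in Q_L$.

 We may hence assume that $r$ is finite and $d(1-1/r)<m$.
 Choose $s>r$ and an integer $k\geq1$ such that $\eta=d/k$ satisfies
 \[
  d(1-1/s)+7\eta<m.
 \]
 Put $\delta=\eps_0/(2k^2+1)$ and fix a finite partition of $\mc C_d$ into cells of diameter at most $\delta$.
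 Let $\Omega$ be the hull of a member of $\mc D(d,r)$ and let $\mu$ be an ergodic measure on $\Omega$.
 The estimates below hold for all $L$ beyond a threshold which depends on $\Omega$.

 We first find almost periods.
 For $0\leq i<k$, let $\nu_i=L^{-i\eta/s}$ and
 \[
  P_i=\big\{u\in Q_{2L}\;\big|\;\mu\{\Lambda\;|\;\dist(\Lambda,\Lambda-u)\geq\delta\}<\nu_i\big\}.
 \]
 By the pointwise ergodic theorem, there is $\Lambda_0\in\Omega$ such that for all $u,u'\in\Z^d$, the sets $\Lambda_0-u$ and $\Lambda_0-u'$ are $(\delta,\nu_i)$-separated if and only if $\mu\{\Lambda\;|\;\dist(\Lambda,\Lambda-(u-u'))\geq\delta\}\geq\nu_i$.
 A maximal separated subset of $\{\Lambda_0-u\;|\;u\in Q_L\}$ thus yields a covering of $Q_L$ by at most $\Sep(\Omega,\delta,\nu_i)$ translates of $P_i$.
 As $\oac(\Omega)<s$, we have $\Sep(\Omega,\delta,\nu_i)\leq L^{(i+1)\eta}$, and therefore $\#P_i\geq L^{d-(i+1)\eta}$.

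 Lemma~\ref{lem: sumset} with $K=\lceil2L^\eta\rceil$ gives a sum $\Sigma_i\ssq Q_{2kL}$ of $k$ subsets of $P_i$, each of size at most $K$, with
 \begin{equation}\label{eq: Sigma large}
  \#\Sigma_i\geq L^{d-(i+3)\eta}.
 \end{equation}
 By the triangle inequality and the invariance of $\mu$,
 \begin{equation}\label{eq: almost period}
  \mu\{\Lambda\;|\;\dist(\Lambda-x,\Lambda-y)\geq k\delta\}\leq k\nu_i
  \qquad\text{whenever }x-y\in\Sigma_i.
 \end{equation}

 Next, we set $S_k=Q_L$ and choose successively sets $S_i\ssq S_{i+1}-\Sigma_i$ with $S_{i+1}\ssq S_i+\Sigma_i$, for $i=k-1,\dots,0$.
 All of the sets $S_{i+1}-\Sigma_i$ lie in $Q=Q_{3k^2L}$.
 By averaging, any subset of $S_{i+1}$ has a proportion of at least $\#\Sigma_i/\#Q$ of its points in some translate $y+\Sigma_i$ with $y\in S_{i+1}-\Sigma_i$.
 A greedy choice therefore achieves
 \[
  \#S_i\leq1+\frac{\#Q}{\#\Sigma_i}\log\#Q\leq L^{(i+4)\eta}.
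 \]
 The final bound also holds for $i=k$.
 Choose maps $\pi_i\colon S_{i+1}\to S_i$ with $x-\pi_i(x)\in\Sigma_i$.
 We make all these choices by a fixed rule, so that the $S_i$ and $\pi_i$ depend only on $L$ and $\Sigma_0,\dots,\Sigma_{k-1}$.

 Given $\Lambda\in\mc C_d$, we call a pair $(i,x)$ with $x\in S_i$ \emph{exceptional} if $i=0$, or if $i>0$ and $\dist(\Lambda-x,\Lambda-\pi_{i-1}(x))\geq k\delta$.
 By \eqref{eq: almost period}, the $\mu$-average of the number of exceptional pairs is at most
 \begin{equation}\label{eq: exceptional}
  L^{4\eta}+\sum_{i=0}^{k-1}kL^{(i+5)\eta-i\eta/s}\leq L^{d(1-1/s)+6\eta}.
 \end{equation}
 Hence, some $\Lambda\in\Omega$ has no more exceptional pairs than this.

 A \emph{description} of $\Lambda$ consists of the summands of the sets $\Sigma_i$, the list of the exceptional pairs $(i,x)$ and, for each of them, the cell which contains $\Lambda-x$.
 If $\Lambda$ and $\Lambda'$ share a description, then induction on $i$ gives
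 \[
  \dist(\Lambda-x,\Lambda'-x)\leq(2ik+1)\delta\qquad\text{for all }x\in S_i.
 \]
 For $i=k$, this is \eqref{eq: close on Q}.
 So the sets with a given description form an $(L,\eps)$-small family.
 Let $\mc N_L$ consist of these families, for all descriptions with summands in $Q_{2L}$ of size at most $K$ and with at most $L^{d(1-1/s)+6\eta}$ exceptional pairs.
 This collection does not depend on $\Omega$.
 Each entry of a description takes $O(\log L)$ bits, so $\#\mc N_L\leq\exp(L^m)$ for large $L$.
\end{proof}

\section{An obstruction to Borel reducibility}\label{sec: obstruction}

From now on, we fix $D$ and $m$ as in Theorem~\ref{thm: windows} and write $m=D-1+\beta$.
Thus, $\beta\in[0,1)$, and $\beta=0$ if $D=2$.
We construct a measure-preserving action and prove that it does not fit into any $m$-compressible class.

\subsection{A family of algebraic actions}\label{sec: action}

Let $\alpha=(\sqrt5-1)/2$.
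Since $\alpha$ is badly approximable, there is $c\geq1$ such that for every non-degenerate interval $I\ssq\T$ and every $h\in\T$,
\begin{equation}\label{eq: gaps}
 \text{the gaps of }\{u\in\Z\;|\;h+u\alpha\in I\}\text{ lie between }\frac1{c|I|}\text{ and }\frac c{|I|}.
\end{equation}
Fix $n_0\geq1$ so large that
\begin{equation}\label{eq: n0}
 \sum_{n\geq n_0}4n\cdot2^{-(1-\beta)n}<1,
\end{equation}
and put $n_j=n_0+j$ for $j\in\N$.
For $n\geq n_0$, let $E_n=\{0\}$ if $D=2$, and otherwise
\[
 E_n=\big\{u\in\Z\;\big|\;0\leq u<2^n,\ \|u\alpha\|<2^{-(1-\beta)n}\big\},
\]
where $\|\cdot\|$ is the distance to the nearest integer.
Then $0\in E_n$, and $\#E_n\geq2^{\beta n}/c$ by \eqref{eq: gaps}.

The \emph{$n$-th block} is the set of all $v\in\N^D$ with $2\cdot2^n\leq v_1<3\cdot2^n$ and $v_2,\dots,v_D<2^n$ such that
\[
 v_2\in E_n\qquad\text{or}\qquad D\geq3\text{ and }v_3=\dots=v_D=0.
\]
The set $\bA_j$ of \emph{addresses of layer $j$} is the union of the \emph{spine} $\N e_1$ and the blocks with $n\geq n_j$.
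An address $v\in\bA_j$ has the \emph{$i$-successor} $v+e_i$ if $v+e_i\in\bA_j$ and if, in the case $i=1$, the address $v$ lies on the spine.

Let $f_1,f_2,f_3$ be the standard basis of $\F_2^3$.
Define linear maps $N_1,N_2,N_3$ by $N_af_a=0$ and $N_af_b=f_a$ for $b\neq a$, so that $N_a^2=0$.
Put $V=(\F_2^3)^{\otimes D}$ and let $N_{i,a}$ act as $N_a$ on the $i$-th factor.
Our phase space is the compact group
\[
 Z=\prod_{j\in\N}V^{\bA_j}
\]
with its Haar probability measure, which we denote by $\mu$ for the rest of the article.
For $1\leq i\leq D$ and $1\leq a\leq3$, we define $g_{i,a}\colon Z\to Z$ by
\begin{equation}\label{eq: generators}
 (g_{i,a}z)_j(v)=
 \begin{cases}
  z_j(v)+N_{i,a}z_j(v+e_i)&\text{if $v\in\bA_j$ has an $i$-successor},\\
  z_j(v)&\text{otherwise}.
 \end{cases}
\end{equation}
These \emph{generators} are continuous involutive automorphisms of $Z$ and hence preserve $\mu$.
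The formula is modelled on the reflection representation of the Coxeter group $\Z/2*\Z/2*\Z/2$.

Let $\omega\colon V\to\F_2$ be the linear form which equals $1$ on each tensor product of basis vectors.
We observe the action through the map
\[
 \lambda\colon Z\to\F_2^\N,\qquad\lambda_j(z)=\omega(z_j(0)).
\]
For $n\geq n_0$, consider the index sets
\begin{align*}
 \bB_n&=\{v\in\N^D\;|\;v_1<3\cdot2^n,\ v_2,\dots,v_D<2^n,\text{ and }v_2\in E_n\text{ or }v_1=0\},\\
 \bB_n^*&=\{v\in\bB_n\;|\;v_1\geq2\cdot2^n\},
\end{align*}
and write $|v|_1=v_1+\dots+v_D$.
With $b_n=\#\bB_n^*=2^{n(D-1)}\cdot\#E_n$, we have
\begin{equation}\label{eq: sizes}
 2^{nm}\leq c\,b_n,\qquad\#\bB_n\leq4b_n,\qquad|v|_1\leq(D+2)2^n\quad\text{for }v\in\bB_n.
\end{equation}
For $v\in\bB_n\setminus\{0\}$, let $i(v)$ be the least $i$ with $v_i>0$.
The \emph{parent} $v^-=v-e_{i(v)}$ again lies in $\bB_n$.

An \emph{$n$-comb} is a map $a\colon\bB_n\setminus\{0\}\to\{1,2,3\}$ such that $a(v)\neq a(v^-)$ whenever $v_{i(v)}\geq2$.
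It determines automorphisms $\gamma_v$ of $Z$ by
\[
 \gamma_0=\mathrm{id}\qquad\text{and}\qquad\gamma_v=g_{i(v),a(v)}\circ\gamma_{v^-}.
\]
In words, a comb follows a non-backtracking ray in direction $D$, then rays in direction $D-1$ from the vertices of the first ray, and so on.
Every comb reads independent bits.

\begin{lemma}\label{lem: independent}
 Let $n\geq n_M$.
 For each $n$-comb, the random variables $z\mapsto\lambda_j(\gamma_vz)$ with $j<M$ and $v\in\bB_n^*$ are independent and uniformly distributed in $\F_2$.
\end{lemma}
\begin{proof}
 Fix $j<M$ and $v\in\bB_n^*$.
 Read from left to right, $\gamma_v$ is a product of $v_1$ generators of direction $1$, then $v_2$ generators of direction $2$, and so on.
 The lattice path from $0$ to $v$ which moves in the directions $1,2,\dots,D$ in this order consists of successors in $\bA_j$.
 Expanding by means of \eqref{eq: generators}, we get
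 \[
  \lambda_j(\gamma_vz)=\omega\big(Nz_j(v)\big)+\big(\text{a linear form in the }z_j(w)\text{ with }|w|_1<|v|_1\big).
 \]
 Here, $N$ is a tensor product of maps, each of which is the identity or has the form $N_{a_k}\cdots N_{a_1}$ with consecutive indices distinct.
 Such a map sends $f_b$ to $f_{a_k}$ for $b\neq a_1$.
 Hence, $\omega\circ N\neq0$.
 The linear forms in question are thus triangular with respect to $|v|_1$ within each layer, and distinct layers involve distinct coordinates.
 So they are linearly independent, which gives the statement.
\end{proof}

Combs can be found inside any set of large measure.
This follows from the mass transport argument for percolation on trees, see H\"aggstr\"om \cite{Haggstrom}.

\begin{lemma}\label{lem: combs}
 For every Borel set $Z_0\ssq Z$ there is a Borel set $Y\ssq Z_0$ with $\mu(Z\setminus Y)\leq4^D\mu(Z\setminus Z_0)$ and the following property.
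 For each $z\in Y$ and $n\geq n_0$, there is an $n$-comb with $\gamma_vz\in Z_0$ for all $v\in\bB_n$.
\end{lemma}
\begin{proof}
 Fix a direction $i$ and let $\Gamma=\Z/2*\Z/2*\Z/2$ act through $g_{i,1},g_{i,2},g_{i,3}$.
 We view $\Gamma$ as a $3$-regular tree, with edges given by left multiplication by the generators.
 Given a Borel set $A\ssq Z$ and $z\in A$, let $T(z)$ be the component of the identity in $\{\gamma\in\Gamma\;|\;\gamma z\in A\}$.
 Let $A'$ be the set of $z\in A$ for which $T(z)$ is infinite, and let $A_k$ be the set of those with $\#T(z)=k$.

 Denote by $\psi(z)$ the number of $a$ with $g_{i,a}z\notin A$.
 A subtree with $k$ vertices has $k+2$ outgoing edges, so $\sum_{\gamma\in T(z)}\psi(\gamma z)=k+2$ on $A_k$.
 If $\gamma\in T(z)$, then $T(\gamma z)=T(z)\gamma^{-1}$.
 Together with the invariance of $\mu$, this gives
 \[
  (k+2)\,\mu(A_k)=\int_{A_k}\sum_{\gamma\in T(z)}\psi(\gamma z)\,d\mu(z)=k\int_{A_k}\psi\,d\mu.
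 \]
 Dividing by $k$ and summing, we get $\mu(A\setminus A')\leq\int_A\psi\,d\mu\leq3\mu(Z\setminus A)$.
 Thus, $\mu(Z\setminus A')\leq4\mu(Z\setminus A)$.

 Now put $Y_0=Z_0$ and $Y_i=Y_{i-1}'$, where the latter is formed with direction $i$.
 From each point of $Y_i$, there starts an infinite non-backtracking ray of direction $i$ within $Y_{i-1}$.
 Hence, $Y=Y_D$ is as required.
\end{proof}

\subsection{Counting along combs}

\begin{theorem}\label{thm: obstruction}
 Let $\mc K$ be an $m$-compressible class of repetitive Delone sets in $\R^d$.
 There is no Borel map $f\colon Z\to\mc K$ such that for all $z\in Z$,
 \begin{enumerate}
  \item[(i)] $f(gz)\cong f(z)$ for each generator $g$, and
  \item[(ii)] the set $\{z'\in Z\;|\;f(z')\cong f(z)\}$ is countable.
 \end{enumerate}
\end{theorem}
\begin{proof}
 Suppose that $f$ is such a map and write $\Omega_z=\Omega(f(z))$.
 The map $z\mapsto\Omega_z$ into the space of compact subsets of $\mc C_d$ is Borel.
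 For each generator $g$, the pairs $(z,G)$ such that the compact set $G\ssq\mc C_d\times\mc C_d$ is the graph of a conjugacy $\Omega_z\to\Omega_{gz}$ form a Borel set.
 By the Jankov--von Neumann theorem \cite[Theorem~18.1]{Kechris}, we can choose conjugacies $\phi_{g,z}\colon\Omega_z\to\Omega_{gz}$ whose graphs depend $\mu$-measurably on $z$.

 By Lusin's theorem, there is a compact set $Z_0\ssq Z$ with $\mu(Z\setminus Z_0)<4^{-D}/2$ on which $\Omega_z$ and all of these graphs depend continuously on $z$.
 Choosing first $\rho$ large and then $\kappa$ small, we may also assume that $f(z)$ is of one fixed type $(\rho,\kappa)$ for all $z\in Z_0$.
 Put $\eps=\kappa/5$.
 The set
 \[
  \mc X=\{(z,\Lambda)\;|\;z\in Z_0,\ \Lambda\in\Omega_z\}
 \]
 is compact.
 Each of the maps $(z,\Lambda)\mapsto\phi_{g,z}(\Lambda)$ on $\mc X$ has a compact graph and is therefore uniformly continuous.

 We first show that one step of the action costs a bounded number of bits.

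 \begin{claim}\label{claim: step}
  There are $K,\ell\in\N$ such that for all $L>\rho+\ell$ and every generator $g$, the following holds.
  Each subset of $\mc X$ whose second coordinates form an $(L,\eps)$-small family splits into at most $K$ parts, on each of which the sets $\phi_{g,z}(\Lambda)$ form an $(L-\ell,\eps)$-small family.
 \end{claim}
 \begin{claimproof}
  By uniform continuity, there are $\delta>0$ with $1/\delta\in\N$ and a finite partition of $Z_0$ with the following property.
  If $(z,\Lambda),(z',\Lambda')\in\mc X$, the points $z,z'$ lie in the same atom, and $\Lambda,\Lambda'$ are $(1/\delta,\delta)$-close, then $\phi_{g,z}(\Lambda)$ and $\phi_{g,z'}(\Lambda')$ are $(1,\eps)$-close for each generator $g$.

  We split the given set according to this partition and to Lemma~\ref{lem: refine}.
  Put $\ell=1+1/\delta$.
  Within one part, the sets $\Lambda-t$ and $\Lambda'-t$ are $(1/\delta,\delta)$-close for all $|t|\leq L-\ell$.
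  Since conjugacies commute with translations, the claim follows.
 \end{claimproof}

 Let $C$ and $(\mc N_L)$ be provided by Definition~\ref{def: compressible} for our $\eps$.
 We put
 \[
  K_1=\exp\big(Cc\,(2\ell(D+2))^m\big)\qquad\text{and}\qquad\zeta=\frac1{4K_1(3K)^4}.
 \]
 For $z\in Z_0$, let $S_L(z)$ be the set of all $z'\in Z_0$ such that some element of $\Omega_z$ is $(L,\eps)$-close to some element of $\Omega_{z'}$.
 The relation $z'\in S_L(z)$ is closed, because $\mc X$ is compact.
 The next claim says that a large patch reveals many bits of $\lambda$.

 \begin{claim}\label{claim: reveal}
  There are integers $L_0>\rho+\ell$ and $M$ such that for each $z\in Z_0$, the set $\lambda(S_{L_0}(z))$ is contained in a set $U(z)\ssq\F_2^\N$ which depends only on the first $M$ coordinates and has Haar measure less than $\zeta$.
 \end{claim}
 \begin{claimproof}
  Put $S(z)=\bigcap_LS_L(z)$.
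  If $z'\in S(z)$, then compactness gives elements of $\Omega_z$ and $\Omega_{z'}$ at Hausdorff distance at most $\eps$.
  By Lemma~\ref{lem: rigid}, we get $f(z')\cong f(z)$.
  In view of (ii), the compact set $\lambda(S(z))$ is countable.
  So it lies in a clopen set $U$ of measure less than $\zeta$.

  There is $L$ such that $\lambda(S_L(y))\ssq U$ for all $y$ in a neighbourhood of $z$ in $Z_0$.
  Otherwise, we would find $y_L\to z$ and $y_L'\in S_L(y_L)$ with $\lambda(y_L')\notin U$.
  An accumulation point of $(y_L')$ would belong to $S(z)\setminus\lambda^{-1}(U)$, which is empty.
  Covering $Z_0$ by finitely many such neighbourhoods proves the claim.
 \end{claimproof}

 Let $Y$ be given by Lemma~\ref{lem: combs}, so that $\mu(Y)>1/2$.
 Let $Y^{(n)}$ be the set of $z\in Y$ such that $\Omega_z$ meets a member of $\mc N_L$ for all $L\geq2^n$.
 These sets increase to $Y$.
 We may thus fix $n\geq n_M$ with $2^n\geq L_0$ such that $Y^{(n)}$ has outer measure greater than $1/2$.
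 Put $L=L_0+\ell(D+2)2^n$.
 By \eqref{eq: sizes}, we have $\#\mc N_L\leq K_1^{b_n}$.

 For each $z\in Y^{(n)}$, choose an $n$-comb as in Lemma~\ref{lem: combs} and an element $\Lambda_0(z)\in\Omega_z$ which lies in a member of $\mc N_L$.
 We transport it along the comb by setting
 \[
  \Lambda_v(z)=\phi_{g,\gamma_{v^-}z}\big(\Lambda_{v^-}(z)\big)\in\Omega_{\gamma_vz},
  \qquad\text{where }g=g_{i(v),a(v)}.
 \]
 Partition $Y^{(n)}$ according to the comb and the member of $\mc N_L$.
 Then refine this partition by Claim~\ref{claim: step}, once for each $v\in\bB_n\setminus\{0\}$, in the order of increasing $|v|_1$.
 We end up with at most
 \[
  K_1^{b_n}(3K)^{\#\bB_n}\leq\big(K_1(3K)^4\big)^{b_n}
 \]
 parts.
 On each of them, the comb is constant and, for every $v\in\bB_n$, the sets $\Lambda_v(z)$ form an $(L-\ell|v|_1,\eps)$-small family.

 Fix a part and a point $y$ in it.
 Since $L-\ell|v|_1\geq L_0$, each point $z$ of this part satisfies $\gamma_vz\in S_{L_0}(\gamma_vy)$.
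 Hence, $\lambda(\gamma_vz)\in U(\gamma_vy)$ for all $v\in\bB_n^*$.
 By Lemma~\ref{lem: independent}, these conditions define a set of measure at most $\zeta^{b_n}$.
 Summing over the parts, we arrive at
 \[
  \tfrac12<\big(K_1(3K)^4\zeta\big)^{b_n}=4^{-b_n},
 \]
 which is absurd.
\end{proof}

\section{Application to regular model sets}\label{sec: model sets}

It remains to realise the action on $Z$ by conjugacies of regular model sets.
We use the scheme $(\R^D,\R^D,\mc L_D)$, where $\mc L_D$ is the product of $D$ copies of the planar lattice
\[
 \mc L_1=\big\{\big(u+\tfrac1{10}(u\alpha-w),\;u\alpha-w\big)\;\big|\;u,w\in\Z\big\}.
\]
Since $\alpha$ is irrational, both projections of $\mc L_1$ are injective and have dense image.

\begin{theorem}\label{thm: realise}
 There are Borel maps $z\mapsto X_z\in\mc S(D)$ and $z\mapsto\Lambda_z\in\mc W(D,m)$ on $Z$ with the following properties.
 \begin{enumerate}
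  \item[(i)] The map $z\mapsto X_z$ is injective, and $X_{gz}$ is conjugate to $X_z$ for each generator $g$.
  \item[(ii)] The hull of $\Lambda_z$ is conjugate to the suspension of $X_z$.
 \end{enumerate}
\end{theorem}

\subsection{Storing the action in minimal subshifts}

Minimality forces us to store each value $z_j(v)$ on a relatively dense set of sites.
At the same time, each copy has to be close to a copy of each of its successors, and only boundedly many copies may share a site.
We achieve this by letting the copies of the spine merge as they move outwards, much as in the H-tree layout of a binary tree.
In this subsection, $C$ denotes varying constants which depend only on $D$ and $m$.

For $j\in\N$ and $n\geq n_j$, choose pairwise disjoint open intervals $J_{j,n}\ssq(0,1)\ssq\T$ of length $4\cdot2^{-(1-\beta)n}$.
By \eqref{eq: n0}, we can place them side by side, approaching $0$ as $n$ increases, so that
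\begin{equation}\label{eq: tail}
 J_{j,n}\ssq\big(0,\,Ck2^{-(1-\beta)k}\big)\qquad\text{whenever }n\geq k\geq n_0.
\end{equation}
Let $I_{j,n}$ be the open interval of length $2^{-n}$ with the same centre as $J_{j,n}$.
For $h\in\T^D$, we write $h+u\alpha=(h_i+u_i\alpha)_i$ and consider the grids
\[
 P_{j,n}(h)=\{p\in\Z^D\;|\;h+p\alpha\in(I_{j,n})^D\}.
\]
By \eqref{eq: gaps}, they are products of subsets of $\Z$ with gaps between $2^n/c$ and $c2^n$.

Given $p\in P_{j,n}(h)$, let $p^+$ be the coordinatewise least element of $P_{j,n+1}(h)$ with $p_i^+\geq p_i+2^{n+1}$ for all $i$.
Join $p+2^ne_1$ to $p^+$ by the lattice path which moves in the directions $1,2,\dots,D$ in this order.
Its length $\ell_p$ lies between $2^n$ and $C2^n$.
For $0\leq k\leq2^n$, let $y_k(p)$ be the point of the path at distance $\lfloor k\ell_p/2^n\rfloor$ from its start.
These points are distinct, and consecutive ones are at distance at most $C$.

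The \emph{level} of an address $v\in\bA_j$ is the least $n\geq n_j$ with $v_1<2^{n+2}$.
A \emph{record} for $h$ is a triple $(j,v,p)$ with $v\in\bA_j$ and $p\in P_{j,n}(h)$, where $n$ is the level of $v$.
Its \emph{site} is
\[
 \begin{cases}
  p+v-2^{n+1}e_1&\text{if }v_1<3\cdot2^n,\\
  y_{v_1-3\cdot2^n}(p)&\text{if }v_1\geq3\cdot2^n.
 \end{cases}
\]
In the second case, $v$ lies on the spine.
If $v$ has an $i$-successor, we define the $i$-successor of the record to be $(j,v+e_i,p)$ if the level stays the same, and $(j,v+e_i,p^+)$ otherwise.
The construction is equivariant: passing from $h$ to $h+u\alpha$ translates all grids and sites by $-u$.

\begin{lemma}\label{lem: records}
 \mbox{}
 \begin{enumerate}
  \item[(a)] The sites of a record and of its successors are at distance at most $C$.
  \item[(b)] Each site carries at most $C$ records.
  \item[(c)] Outside a closed set $\Xi_0\ssq\T^D$ with $\uboxdim(\Xi_0)\leq m$, the set of records at the site $0$ is a locally constant function of $h$.
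 \end{enumerate}
\end{lemma}
\begin{proof}
 Part (a) follows from the definitions, since $y_0(p)=p+2^ne_1$ and $y_{2^n}(p)=p^+$.

 For (b), let $(j,v,p)$ be a record of level $n$ at a site $y$.
 We claim that
 \begin{equation}\label{eq: slab}
  h_i+y_i\alpha\in J_{j,n}\cup J_{j,n+1}\qquad\text{for some }i.
 \end{equation}
 If $v_1<3\cdot2^n$ and $v_2\in E_n$, then $y_2=p_2+v_2$, and \eqref{eq: slab} holds for $i=2$ by the definition of $E_n$.
 If $v_1<3\cdot2^n$ and $v_2\notin E_n$, then $y_D=p_D$.
 If $v_1\geq3\cdot2^n$, then $y_D=p_D$ or $y_1=p_1^+$.
 This proves \eqref{eq: slab}.

 As the intervals $J_{j,n}$ are disjoint, at most $2D$ pairs $(j,n)$ occur at $y$.
 For each of them, $|p-y|\leq C2^n$ leaves at most $C$ choices for $p$.
 Given $j$, $n$ and $p$, at most two addresses have the site $y$.

 For (c), let $H_{j,n}$ be the set of $h\in\T^D$ with some coordinate in the closure of $J_{j,n}\cup J_{j,n+1}$.
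 By \eqref{eq: slab}, there are no records of layer $j$ and level $n$ at the site $0$ unless $h\in H_{j,n}$.
 These records are determined by which of the points $h_i+u\alpha$ with $|u|\leq C2^n$ belong to $I_{j,n}$ and to $I_{j,n+1}$.
 They are thus locally constant outside the closed set
 \[
  G_{j,n}=\{h\in H_{j,n}\;|\;h_i+u\alpha\in\partial I_{j,n}\cup\partial I_{j,n+1}\text{ for some $i$ and some }|u|\leq C2^n\}.
 \]
 By \eqref{eq: tail}, the family $(H_{j,n})$ is locally finite away from $G_\infty=\{h\;|\;h_i=0\text{ for some }i\}$.
 So $\Xi_0=G_\infty\cup\bigcup_{j,n}G_{j,n}$ is closed, and the records at $0$ are locally constant on its complement.

 We now cover $\Xi_0$ by cubes of side $2^{-k}$.
 By \eqref{eq: tail}, the set $G_\infty$ and all $G_{j,n}$ with $n>k$ together need at most $Ck2^{\beta k}2^{k(D-1)}=Ck2^{km}$ cubes.
 Let $n\leq k$.
 The set $H_{j,n}$ is a union of $2D$ slabs of width at most $4\cdot2^{-(1-\beta)n}$, and $G_{j,n}$ is its intersection with at most $C2^n$ coordinate hyperplanes.
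 Each hyperplane transversal to a slab contributes at most $C2^{-(1-\beta)n}2^{k(D-1)}$ cubes.
 By \eqref{eq: gaps}, at most $C2^{\beta n}$ of the parallel hyperplanes meet the slab, and each of them contributes at most $C2^{k(D-1)}$ cubes.
 Hence, $G_{j,n}$ needs at most $C2^{\beta n}2^{k(D-1)}\leq C2^{km}$ cubes.
 In total, $Ck^22^{km}$ cubes suffice.
\end{proof}

At each site $y$, we list the records $(j,v,p)$ in the lexicographic order of $(j,v,p-y)$.
Let $\chi$ be the indicator function of $[1-\alpha,1)\ssq\T$.
For $z\in Z$ and $h\in\T^D$, the symbol $F_z(h)$ consists of the following data.
\begin{itemize}
 \item The bits $\chi(h_1),\dots,\chi(h_D)$.
 \item For each entry $(j,v,p)$ of the list at the site $0$, the value $z_j(v)\in V$.
 \item For each such entry and each $i$ for which it has an $i$-successor, the site of this successor and its position in the list there.
\end{itemize}
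Note that $j$, $v$ and $p$ themselves are not stored.
By Lemma~\ref{lem: records}, the symbols come from a finite alphabet $\mc A$ which does not depend on $z$.
Moreover, all $F_z$ are locally constant outside one closed set $\Xi$ with $\uboxdim(\Xi)\leq m$.
Indeed, we may take the union of finitely many translates of $\Xi_0$ and the hyperplanes $h_i=0$ and $h_i=1-\alpha$.

As $m<D$, the set $\Xi$ has measure zero.
So we can fix $h^0\in\T^D$ with $h^0+u\alpha\notin\Xi$ for all $u\in\Z^D$.
We define
\[
 \xi_z(u)=F_z(h^0+u\alpha)\qquad\text{and}\qquad X_z=\overline{\{\sigma^u\xi_z\;|\;u\in\Z^D\}}.
\]
By equivariance, $\xi_z(u)$ describes the site $u$ for $h^0$.
Every finite pattern of $\xi_z$ reappears at all return times of $h^0$ to a neighbourhood of itself, and these are relatively dense.
Hence, $X_z$ is minimal.
The map $z\mapsto\xi_z$ is continuous, so $z\mapsto X_z$ is Borel.

We also need to read off the position in the torus from the symbols.
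With $\{\cdot\}$ the fractional part, we have for $x\in[0,1)$ and $u\geq0$ that
\[
 \{x+u\alpha\}=x+u\alpha-\sum_{k<u}\chi(x+k\alpha).
\]
By \eqref{eq: gaps}, the minimum of the left-hand side over $0\leq u<N$ is at most $C/N$.
So the first $N$ bits $\chi(x+k\alpha)$ determine $x$ up to an error of $C/N$.
It follows that there is a continuous map $\theta\colon X_z\to[0,1]^D$ with
\[
 \theta(\sigma^u\xi_z)=\big(\{h_i^0+u_i\alpha\}\big)_{i}\qquad\text{for all }u\in\Z^D,
\]
and that this map is given by the same rule for all $z$.

\begin{proof}[Proof of Theorem~\ref{thm: realise}(i)]
 Given a generator $g=g_{i,a}$, consider the following rule.
 To the value of each entry with an $i$-successor, add the image under $N_{i,a}$ of the value of this successor, and leave all other data unchanged.
 As the successor is located by the stored data, this is a sliding block code.
 By \eqref{eq: generators}, it maps $\xi_z$ to $\xi_{gz}$, and it maps $\xi_{gz}$ back to $\xi_z$.
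 It is therefore a conjugacy between $X_z$ and $X_{gz}$.

 Suppose that $X_z=X_{z'}$.
 Then $\xi_z=\lim_k\sigma^{u_k}\xi_{z'}$ for some sequence $(u_k)$ in $\Z^D$.
 Applying $\theta$, we see that $h^0+u_k\alpha\to h^0$.
 Since $F_{z'}$ is locally constant at each point of the orbit of $h^0$, the limit equals $\xi_{z'}$.
 Every address of every layer occurs in some record, so $\xi_z=\xi_{z'}$ gives $z=z'$.
\end{proof}

\subsection{The windows and the proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm: realise}(ii)]
 Choose distinct numbers $\tau_a\in(0,1/4)$, $a\in\mc A$, in the first projection of $\mc L_1$.
 Put $\theta_0=\theta(\xi_z)$, which does not depend on $z$.
 With $\Psi$ as in \eqref{eq: Psi}, we define
 \[
  \Lambda_z=\Psi(\xi_z)-\tfrac1{10}\theta_0.
 \]
 This set depends continuously on $z$.
 By Lemma~\ref{lem: suspension}, its hull is conjugate to the suspension of $X_z$ and is hence minimal.
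 It remains to exhibit a window.

 Let $\tilde\Xi$ be the preimage of $\Xi$ in $[0,1]^D$.
 It contains the boundary of the cube.
 The sets
 \[
  O_{z,a}=\{x\in[0,1]^D\setminus\tilde\Xi\;|\;F_z(x)=a\}
 \]
 are open in $\R^D$, and their boundaries lie in $\tilde\Xi$.
 Therefore,
 \[
  W_z=\Big([0,1]^D\cup\bigcup_{a\in\mc A}\big(\overline{O_{z,a}}+\tau_a^*e_1\big)\Big)-\theta_0
 \]
 is compact and equal to the closure of its interior.
 Its boundary is contained in finitely many translates of $\tilde\Xi$.
 So $W_z$ is a regular window with $\uboxdim(\partial W_z)\leq m$.

 Consider the lattice point $(x,x^*)\in\mc L_D$ with parameters $u,w\in\Z^D$.
 The point $x^*+\theta_0=\theta_0+u\alpha-w$ projects to $h^0+u\alpha\notin\Xi$.
 It lies in $[0,1]^D$ if and only if it equals $\theta(\sigma^u\xi_z)$, and then $x=x_u-\theta_0/10$ in the notation of \eqref{eq: Psi}.
 It lies in $\overline{O_{z,a}}$ if and only if, in addition, $\xi_z(u)=a$.
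 Since $(\tau_ae_1,\tau_a^*e_1)\in\mc L_D$, we conclude that $\oplam(W_z)=\Lambda_z$.
 In particular, $\Lambda_z$ has finite local complexity, as every model set does, and belongs to $\mc W(D,m)$.
\end{proof}

A conjugacy between subshifts is a sliding block code, so each subshift over $\mc A$ is conjugate to only countably many others.
Together with Lemma~\ref{lem: suspension}, this shows that both maps of Theorem~\ref{thm: realise} satisfy conditions (i) and (ii) of Theorem~\ref{thm: obstruction}.
These conditions are preserved under composition with a Borel reduction.

\begin{proof}[Proof of Theorem~\ref{thm: windows}]
 By Theorem~\ref{thm: compress}, the class $\mc D(d,r)$ is $m$-compressible.
 Composing $z\mapsto\Lambda_z$ with a reduction of $\mc W(D,m)$ to this class would contradict Theorem~\ref{thm: obstruction}.
 Next, \eqref{eq: FGJK} gives
 \begin{equation}\label{eq: inclusion}
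  \mc W(D,m')\ssq\mc M\big(D,D/(D-m')\big)\qquad\text{for all }m'\in[0,D).
 \end{equation}
 For $r=D/(D-m')$, we have $D(1-1/r)=m'$.
 So $\mc W(D,m)$ does not reduce to its subclass $\mc W(D,m')$ if $m'<m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: ac}]
 If $s=\infty$, we replace it by a finite number larger than $r$ and $d$.
 Put $D=d$ and $m=d(1-1/s)$.
 Then $m\in[d-1,d)$ and $d(1-1/r)<m$.
 By \eqref{eq: inclusion}, the class $\mc M(d,s)$ contains $\mc W(d,m)$, which does not reduce to $\mc D(d,r)$ by Theorem~\ref{thm: windows}.
 The reductions in the other direction are inclusions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: dimension}]
 Put $D=d+1$ and $m=d$.
 By \eqref{eq: inclusion} and Theorem~\ref{thm: windows}, the class $\mc M(d+1,d+1)$ does not reduce to $\mc D(d,\infty)$.
 Likewise, $\mc S(d+1)$ does not reduce to $\mc S(d)$.
 Otherwise, we could compose $z\mapsto X_z$ with such a reduction and with \eqref{eq: subshifts to Delone}, contradicting Theorem~\ref{thm: obstruction}.

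 For the reductions in the other direction, consider $\Lambda\mapsto\Lambda\times\Z$.
 This map preserves repetitivity and the property of being a regular model set from a Euclidean scheme.
 The hull of $\Lambda\times\Z$ is $\Omega(\Lambda)\times\T$, and $\Omega(\Lambda)$ is its quotient by the translations in the last coordinate.
 Hence, $\Lambda\cong\Lambda'$ if and only if $\Lambda\times\Z\cong\Lambda'\times\Z$.
 For subshifts, we extend each configuration constantly in the new direction.
\end{proof}

\begin{remark}
 \mbox{}
 \begin{itemize}
  \item[(a)] The exponent in Theorem~\ref{thm: compress} is sharp for $d\geq3$ and $d\leq r<\infty$.
  Indeed, applying Theorem~\ref{thm: obstruction} to the map $z\mapsto\Lambda_z$ itself shows that $\mc M(d,r)$ is not $m$-compressible for $m=d(1-1/r)$.
  \item[(b)] The proofs exclude more than reductions.
  In the situation of Theorem~\ref{thm: windows}, there is not even a Borel map $\mc W(D,m)\to\mc D(d,r)$ which respects conjugacy and is countable-to-one on conjugacy classes.
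 \end{itemize}
\end{remark}

\begin{thebibliography}{DDS{\etalchar{+}}26}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[AK00]{AdamsKechris}
S.~Adams and A.~S.~Kechris.
Linear algebraic groups and countable Borel equivalence relations.
\emph{J. Amer. Math. Soc.}, 13(4):909--943, 2000.

\bibitem[BG13]{BaakeGrimm}
M.~Baake and U.~Grimm.
\emph{Aperiodic Order. Vol.~1: A Mathematical Invitation}.
Cambridge University Press, 2013.

\bibitem[BGG23]{BGG}
M.~Baake, F.~G\"ahler and P.~Gohlke.
Orbit separation dimension as complexity measure for primitive inflation tilings.
arXiv:2311.03541, 2023.

\bibitem[BL04]{BaakeLenz}
M.~Baake and D.~Lenz.
Dynamical systems on translation bounded measures: pure point dynamical and diffraction spectra.
\emph{Ergodic Theory Dynam. Systems}, 24(6):1867--1893, 2004.

\bibitem[Cle09]{Clemens}
J.~D.~Clemens.
Isomorphism of subshifts is a universal countable Borel equivalence relation.
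\emph{Israel J. Math.}, 170:113--123, 2009.

\bibitem[DDS26]{Dai}
X.~Dai, W.~Deng, Y.~Shi, T.~Wu and Y.~Yang.
The Borel complexity of conjugacy for Cantor minimal systems.
arXiv:2609.12031, 2026.

\bibitem[DGK26]{Deka}
K.~Deka, F.~Garc\'ia-Ramos, K.~Kasprzak, P.~Kunde and D.~Kwietniak.
The conjugacy and flip conjugacy problem for Cantor minimal systems.
arXiv:2609.14656, 2026.

\bibitem[FGJ16]{FGJ}
G.~Fuhrmann, M.~Gr\"oger and T.~J\"ager.
Amorphic complexity.
\emph{Nonlinearity}, 29(2):528--565, 2016.

\bibitem[FGJK23]{FGJK}
G.~Fuhrmann, M.~Gr\"oger, T.~J\"ager and D.~Kwietniak.
Amorphic complexity of group actions with applications to quasicrystals.
\emph{Trans. Amer. Math. Soc.}, 376:2395--2418, 2023. arXiv:2101.05034.

\bibitem[GJS16]{GJS}
S.~Gao, S.~Jackson and B.~Seward.
Group colorings and Bernoulli subflows.
\emph{Mem. Amer. Math. Soc.}, 241, 2016.

\bibitem[H\"ag97]{Haggstrom}
O.~H\"aggstr\"om.
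Infinite clusters in dependent automorphism invariant percolation on trees.
\emph{Ann. Probab.}, 25(3):1423--1436, 1997.

\bibitem[Kay17]{Kaya}
B.~Kaya.
The complexity of the topological conjugacy problem for Toeplitz subshifts.
\emph{Israel J. Math.}, 220:873--897, 2017.

\bibitem[Kec95]{Kechris}
A.~S.~Kechris.
\emph{Classical Descriptive Set Theory}.
Springer, 1995.

\bibitem[KS14]{KS14}
J.~Kellendonk and L.~Sadun.
Meyer sets, topological eigenvalues, and Cantor fiber bundles.
\emph{J. Lond. Math. Soc.}, 89(1):114--130, 2014.

\bibitem[KS17]{KS17}
J.~Kellendonk and L.~Sadun.
Conjugacies of model sets.
\emph{Discrete Contin. Dyn. Syst.}, 37(7):3805--3830, 2017.

\bibitem[KT97]{KatokThouvenot}
A.~Katok and J.-P.~Thouvenot.
Slow entropy type invariants and smooth realization of commuting measure-preserving transformations.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 33(3):323--338, 1997.

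\bibitem[Mey72]{Meyer}
Y.~Meyer.
\emph{Algebraic Numbers and Harmonic Analysis}.
North-Holland, 1972.

\bibitem[Pet99]{Petersen}
K.~Petersen.
Factor maps between tiling dynamical systems.
\emph{Forum Math.}, 11(4):503--512, 1999.

\bibitem[RS01]{RadinSadun}
C.~Radin and L.~Sadun.
Isomorphism of hierarchical structures.
\emph{Ergodic Theory Dynam. Systems}, 21(4):1239--1248, 2001.

\bibitem[ST17]{SabokTsankov}
M.~Sabok and T.~Tsankov.
On the complexity of topological conjugacy of Toeplitz subshifts.
\emph{Israel J. Math.}, 220:583--603, 2017.

\bibitem[Tho03]{Thomas}
S.~Thomas.
The classification problem for torsion-free abelian groups of finite rank.
\emph{J. Amer. Math. Soc.}, 16(1):233--258, 2003.

\end{thebibliography}

\end{document}
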